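# The minimum number of empty pentagons is quadratic, and that of empty hexagons is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large set of $n$ points in general position in the plane spans $\Omega(n^2)$ empty convex pentagons and at least $(1+c)n^2$ empty triangles, for an absolute constant $c>0$. We also construct $n$-point sets with at most $n^2e^{-c\sqrt{\log n}}$ empty convex hexagons. The conjectured quadratic growth therefore holds for pentagons and fails for hexagons.

## 1. Introduction

Let $P$ be a finite planar point set in general position. A *$k$-hole* of $P$ is a convex $k$-gon with vertices in $P$ and no point of $P$ in its interior. Let $h_k(P)$ be the number of $k$-holes, and let $h_k(n)$ be its minimum over all $n$-point sets.

**Previous results.** Horton [10] showed that $h_k(n)=0$ for $k\ge7$. For $k=3,4,5,6$ the best upper bounds are quadratic, with leading constants $1.6196$, $1.9397$, $1.0207$ and $0.2006$ (Bárány and Valtr [6]). All four functions have been conjectured to be quadratic; see [12].

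- Bárány and Füredi [4] proved $h_3(n)\ge(1-o(1))n^2$ and $h_4(n)\ge(\frac12-o(1))n^2$ in 1987. Only the lower-order terms have been improved since [1]. Bárány and Károlyi [5] asked whether $h_3(n)\ge(1+c)n^2$.
- When Aichholzer et al. [2] discussed the problem of a quadratic lower bound for $h_5(n)$, only linear bounds were known. The first superlinear bound was $\Omega(n\log^{4/5}n)$ [1]. The best is $\Omega(n^{20/11})$, by Astudillo-Marbán and Solé-Pi [3]. Nicolás [12] independently obtained $\Omega(n^{3/2})$.
- The best lower bound for $h_6(n)$ is linear. It comes from the empty hexagon theorem of Gerken [9] and Nicolás [11].

**New results.**

**Theorem 1.** *There is $c>0$ such that, for all sufficiently large $n$,*
$$h_5(n)\ge cn^2,\qquad h_3(n)\ge(1+c)n^2,\qquad h_4(n)\ge\left(\tfrac12+c\right)n^2 .$$

**Theorem 2.** *There is $c>0$ such that, for all sufficiently large $n$,*
$$h_6(n)\le n^2e^{-c\sqrt{\log n}} .$$

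Thus $h_k(n)=\Theta(n^2)$ precisely for $k=3,4,5$.

We use two published results. Assume that the $x$-coordinates in $P$ are distinct. A triangle is *generated* if it consists of the leftmost vertex of a 5-hole and the two vertices not adjacent to it. Let $\tau(P)$ be the number of generated triangles, so $h_5(P)\ge\tau(P)$. García [8] proved that if $P$ has $n$ points, $H$ of them on its convex hull, then
$$h_3(P)=n^2-5n+H+4+\tau(P). \tag{1}$$
Pinchasi, Radoičić and Sharir [13] proved $h_4(n)\ge h_3(n)-n^2/2-O(n)$. Theorem 1 therefore follows from the bound $\tau(P)=\Omega(n^2)$, which we prove in Sections 2 and 3. Section 4 proves Theorem 2 and can be read independently.

## 2. Triangles with a given leftmost and rightmost vertex

In Sections 2 and 3 we identify the points of $P$ with $1,\dots,n$, from left to right. A point $b$ is *between* $a$ and $c$ if $a<b<c$. The *length* of the pair $(a,c)$ is the integer $c-a$.

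Let $U(a,c)$ be the set of points $b$ between $a$ and $c$ and above the line $ac$ for which the triangle $abc$ is empty. Define $L(a,c)$ in the same way below the line. The classical bound $h_3(n)\ge(1-o(1))n^2$ corresponds to each of these sets having one element. Define the *defect*
$$\Delta=\Delta(P)=\sum_{a<c}\Big(\big||U(a,c)|-1\big|+\big||L(a,c)|-1\big|\Big).$$

**Proposition 3.** *For $n\ge2$ we have $\Delta\ge\kappa n^2$, where $\kappa=10^{-7}$.*

We first show that if the defect is small, then most pairs are diagonals of 4-holes with two short opposite sides. These sides form convex chains with few points inside, and such chains force a large defect. Convex chains facing a common edge also play a central role in [3, 12].

### 2.1. Good pairs

Call $(a,c)$ *good* if $|U(a,c)|=|L(a,c)|=1$, and *bad* otherwise. There are at most $\Delta$ bad pairs. Pairs of length one are bad, so $\Delta\ge n-1$.

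A *witness* is a triple $a<b<c$ such that $b$ belongs to one of $U(a,c)$ and $L(a,c)$, and that set has at least two elements. There are at most $2\Delta$ witnesses.

We repeatedly use the following fact and its mirror image for $L$.

> **(F)** If $U(a,c)=\{b\}$, then every other point $s$ between $a$ and $c$ and above $ac$ lies above both lines $ab$ and $bc$.

Indeed, the point of $P\setminus\{a,c\}$ in the closed triangle $asc$ nearest to $ac$ belongs to $U(a,c)$. Hence $b$ lies inside this triangle.

For a good pair, write $U(a,c)\cup L(a,c)=\{a',c'\}$ with $a<a'<c'<c$. The points $a,a',c,c'$, in this cyclic order, form a 4-hole $Q(a,c)$.

When $a$ is fixed, $\operatorname{sl}(p)$ denotes the slope of $ap$. By (F), $a'$ and $c'$ are the two neighbours of $c$ in slope order among the points between $a$ and $c$.

**Lemma 4.** *Summing over good pairs, $\sum(c-c')\le4\Delta n$ and $\sum(a'-a)\le4\Delta n$.*

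*Proof.* For each $a<n$, build a binary search tree $T_a$ by inserting $a+1,a+2,\dots,n$ in this order, with keys $\operatorname{sl}(\cdot)$. The parent of a new node is the more recently inserted of its neighbours in key order. So if $(a,c)$ is good, the parent of $c$ in $T_a$ is $c'$.

Symmetrically, build $T'_c$ by inserting $c-1,\dots,1$, keyed by slope from $c$. If $(a,c)$ is good, the parent of $a$ in $T'_c$ is $a'$.

Suppose that $w$ has two children $x<y$ in $T_a$. By vertical symmetry, assume $\operatorname{sl}(x)<\operatorname{sl}(w)<\operatorname{sl}(y)$. If $(a,x)$ or $(a,y)$ is bad, charge $(a,w)$ to such a pair. Each bad pair receives at most one charge of this kind.

Otherwise,
$$U(a,x)=\{w\},\qquad L(a,y)=\{w\},\qquad U(a,y)=\{v\},$$
where $a<v<w<x<y$. We claim that $(v,y)$ is bad.

The point $v$ is above $ax$, so by (F) it is above the line $wx$. Equivalently, $x$ is above the line $vw$. On the other hand, $w$ and $x$ are below $ay$, hence below $vy$. The triangle $vwy$ lies in $Q(a,y)$, so $w\in L(v,y)$. If $(v,y)$ were good, (F) would put $x$ below the line $vw$. This proves the claim.

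Charge $(a,w)$ to $(v,y)$. Here $a$ is a child of $v$ in $T'_y$, and $w$ is the parent of $y$ in $T_a$. So each bad pair receives at most two charges of this kind.

The trees $T_a$ therefore have at most $3\Delta$ nodes with two children in total, and at most $3\Delta+n-1\le4\Delta$ leaves. Along a path from a root to a leaf, the differences between child and parent are positive and sum to at most $n$. These paths cover all tree edges, which proves the first inequality. The second is symmetric. ∎

Put $D=n/1000$. Call a good pair $(a,c)$ *typical* if

1. $c-a>2D$, $a'-a\le D$ and $c-c'\le D$; and
2. $Q(a,c)$ cannot be extended to a 5-hole by adding a vertex across the side $a'c$ or across the side $ac'$.

Suppose that $a,a',f,c,c'$ is a 5-hole, in this cyclic order. Its leftmost vertex is $a$, and $f>c$ because $(a,c)$ is good. Then $(a,c,f)$ is a witness, since $c'$ and $c$ lie on the same side of $af$. Extensions across $ac'$ are symmetric. So at most $4\Delta$ good pairs violate condition 2.

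Together with Lemma 4, this bounds the number $N_0$ of pairs that are not typical:
$$N_0\le\Delta+2Dn+\frac{8\Delta n}{D}+4\Delta=8005\Delta+\frac{n^2}{500}. \tag{2}$$

### 2.2. Fans

Partition the typical pairs into *left fans*: two pairs are in the same left fan if they have the same $a$, the same $a'$, and $a'$ on the same side (above or below) of $ac$. There are at most $2Dn$ left fans. Define *right fans* symmetrically, using $c$, $c'$ and the side of $c'$.

Consider a left fan $\Phi=\{(a,c_1),\dots,(a,c_g)\}$ with $c_1<\dots<c_g$. We describe the case in which $a'$ lies below the lines $ac_i$; the other case is its mirror image. Write $U(a,c_i)=\{d_i\}$ and
$$\Gamma_\Phi=\operatorname{conv}\{d_1,c_1,\dots,d_g,c_g\}.$$

**Lemma 5.** *Each segment $d_ic_i$ is an edge of the lower boundary of $\Gamma_\Phi$. In particular, $d_1<c_1\le d_2<c_2\le\cdots$.*

*Proof.* Let $i<j$. The point $c_i$ is above the line $aa'$. By (F) for $L(a,c_j)=\{a'\}$, it must lie above $ac_j$. Hence so does $d_i$. Now (F) for $U(a,c_j)$ shows that $d_i$ and $c_i$ lie on or above the line $d_jc_j$, and that
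$$\operatorname{sl}(a')<\operatorname{sl}(c_j)<\operatorname{sl}(d_j)\le\operatorname{sl}(c_i)<\operatorname{sl}(d_i). \tag{3}$$

Conversely, let $q\in\{d_j,c_j\}\setminus\{c_i\}$. By (3), $q$ lies in the wedge at $a$ between $a'$ and $c_i$. It is beyond the segment $a'c_i$, because $aa'c_i$ is empty.

If $q$ were below the line $d_ic_i$, then $a,a',q,c_i,d_i$ would be a convex pentagon. Replace $q$ by the point of $P\setminus\{a',c_i\}$ in the closed triangle $a'qc_i$ nearest to $a'c_i$. This gives a 5-hole that violates condition 2. So $q$ is above the line $d_ic_i$. ∎

Let $t_\Phi$ be the number of points of $P$ in the interior of $\Gamma_\Phi$.

**Lemma 6.** *Summing over left fans, $\sum t_\Phi\le2N_0$.*

*Proof.* Call $p$ *near* if $a<p\le a+D$. Let $s\in P$ be interior to $\Gamma_\Phi$. By Lemma 5, condition 1 and (3),
$$s>d_1>a+D,\qquad \operatorname{sl}(a')<\operatorname{sl}(s)<\operatorname{sl}(d_1).$$
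By (F) for $(a,c_1)$, no near point has slope strictly between $\operatorname{sl}(a')$ and $\operatorname{sl}(d_1)$. So $a'$ is the predecessor of $s$ in slope order among the near points. Thus $(a,s)$ arises from at most one fan with $a'$ below, and likewise from at most one with $a'$ above.

It remains to show that $(a,s)$ is not typical. Suppose it is, and let $a''$ be the near point in $U(a,s)\cup L(a,s)$. This point is a neighbour of $s$ in slope order among the points between $a$ and $s$, which include $a'$ and $d_1$. Hence $\operatorname{sl}(a')\le\operatorname{sl}(a'')\le\operatorname{sl}(d_1)$, which forces $a''=a'$. Then $(a,s)\in\Phi$, so $s$ is on the boundary of $\Gamma_\Phi$, a contradiction. ∎

### 2.3. Proof of Proposition 3

Let $N_1=\binom n2-N_0$. *Mark* a typical pair if its left fan is at least as large as its right fan. Reflecting $P$ in a vertical line if necessary, we may assume that at least $N_1/2$ pairs are marked.

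Take a left fan $\Phi$ as above, with $g=g_\Phi$ pairs, of which $\mu=\mu_\Phi$ are marked. There are at least $\binom\mu2-\mu$ choices of marked indices $i<j$ with $c_i\ne d_j$. For each choice, $d_i<c_i<d_j<c_j$ are vertices of the lower boundary of $\Gamma_\Phi$. If both triangles
$$d_ic_ic_j\qquad\text{and}\qquad d_id_jc_j$$
are empty, then $(d_i,c_i,c_j)$ is a witness. In that case, give it weight $1/g$.

For fixed $j$, the triangles of the first kind have disjoint interiors. For fixed $i$, the same holds for the second kind. So each interior point of $\Gamma_\Phi$ spoils at most $2\mu$ choices. The fan therefore distributes total weight at least
$$\frac1g\left(\binom\mu2-\mu-2\mu t_\Phi\right)\ge\frac{\mu^2}{2g}-\frac32-2t_\Phi .$$

Each witness $(d,c,e)$ receives total weight at most 1. To see this, note that it receives weight only through marked pairs $(a,c)$ with $c'=d$, at most once through each. The side of $ac$ containing $d$ is opposite to the side of $de$ containing $c$, so it is determined by the witness. All these pairs thus belong to one right fan, say of size $g'$. Since they are marked, each contributes at most $1/g'$.

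By Cauchy–Schwarz, $\sum\mu_\Phi^2/g_\Phi\ge N_1/4$. Summing over the fans and using Lemma 6, $\binom n2\ge n^2/4$ and (2), we obtain
$$2\Delta\ge\frac{N_1}{8}-3Dn-4N_0\ge\frac{n^2}{32}-3Dn-5N_0\ge\left(\frac1{32}-\frac{13}{1000}\right)n^2-40025\Delta .$$
Hence $\Delta\ge10^{-7}n^2$. ∎

## 3. Proof of Theorem 1

The defect also counts empty sets $U(a,c)$ and $L(a,c)$, and these need not produce 5-holes. We show that, unless $\tau=\tau(P)$ is large, they cannot be frequent at many different scales.

Call $(a,c)$ *open* if $L(a,c)=\emptyset$, that is, if no point between $a$ and $c$ lies below $ac$.

**Lemma 7.** *After discarding at most $\tau+O(n^{3/2})$ open pairs, the remaining ones satisfy*
$$\sum\frac1{c-a}\le8n .$$

*Proof.* For an open pair $(a,c)$, let $c^+$ be the first point to the right of $c$ that lies below the line $ac$. Let $a^-$ be the first such point to the left of $a$. Then $(a,c^+)$ is the next longer open pair with left end $a$, and $(a^-,c)$ is the next longer open pair with right end $c$.

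For fixed $a$, there are therefore at most $\sqrt n+1$ open pairs for which $c^+$ does not exist or $c^+-c>\sqrt n$. The same holds for $a^-$ when $c$ is fixed. After discarding $O(n^{3/2})$ pairs, we may assume that both points exist and
$$a-a^-\le\sqrt n,\qquad c^+-c\le\sqrt n,\qquad c-a>\sqrt n .$$

All points between $a^-$ and $c^+$, except $a$ and $c$, lie above the line $ac$. So $a^-,a,c,c^+$ is a 4-hole. The lines $a^-a$ and $cc^+$ meet at a point $z$ above the segment $ac$.

Suppose that the triangle $azc$ has points of $P$ in its interior, and let $b$ be one nearest to $ac$. Then $a^-,a,b,c,c^+$ is a 5-hole, and it generates the triangle $a^-bc$. This triangle determines $(a^-,c)$, and hence $(a,c)$. So at most $\tau$ pairs are of this kind, and we discard them too.

For a remaining pair, put $m=(a+c)/2$. Either no point $p$ with $a<p<m$ is to the right of $z$, or no point $p$ with $m<p<c$ is to the left of $z$. By symmetry, it suffices to bound the contribution of the first case by $4n$.

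In this case, every $p$ with $a<p<m$ is above $ac$ and outside the triangle $azc$. It is therefore above the line $a^-a$, so $(a^-,p)$ is not open.

Let $f$ be the least length exceeding $\sqrt n$ of an open pair with left end $a^-$. It depends only on $a^-$. We have just shown that $m-a^-\le f\le c-a^-$. Consequently,
$$f\le c-a^-\le2f,\qquad c-a\ge\frac{c-a^-}2\ge\frac f2 .$$
For a given $a^-$ there are at most $f+1$ choices of $c$, each of which determines $a$. Their total contribution is at most $2(f+1)/f\le4$. ∎

Apply Lemma 7 to the empty sets $L(a,c)$, and its mirror image to the empty sets $U(a,c)$. Let $\rho_m$ be the total number of pairs of length less than $m$ retained in the two applications. Summing over powers of two gives
$$\sum_{m=2^j}\frac{\rho_m}{m}\le\sum_{\text{retained}}\frac2{c-a}\le32n. \tag{4}$$

Let $I$ consist of $m\ge3$ consecutive points of $P$. Let $Z(I)$ be the number of empty sets $U(a,c)$ and $L(a,c)$ with $a,c\in I$. By the definition of the defect and by (1),
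$$\Delta(I)=h_3(I)-m(m-1)+2Z(I)\le\tau(I)+2Z(I).$$

Take $\lfloor n/m\rfloor\ge n/(2m)$ disjoint sets $I$ of this form. Their holes are holes of $P$, so Proposition 3 gives
$$\frac{\kappa nm}{2}\le2\rho_m+5\tau+O(n^{3/2}).$$
Divide by $m$ and sum over the $J=130/\kappa$ largest powers of two not exceeding $n$. By (4),
$$65n\le64n+\frac{2^{J+1}}{n}\left(5\tau+O(n^{3/2})\right).$$
Since $J$ is an absolute constant, $\tau=\Omega(n^2)$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We stack blocks at very different heights. Each block is a projective image of a slightly distorted grid with $M$ long layers.

Seen from a higher block, the layers are separate and nearly convex, and a hole can usually use only two points from one of them. Seen from a lower block, the same grid lines up in short convex rows, and a hole can usually use only three of its points. So most holes that join two blocks have at most five vertices.

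### 4.1. The layers

Let $Z$ be a point set with distinct $x$-coordinates. A nonempty subset $A\subseteq Z$ is *open above* if no point of $Z$ lies vertically above a segment joining two points of $A$. Define *open below* similarly.

The next lemma combines a dyadic pattern like Horton's [10] with rapidly growing coordinates as in [7].

**Lemma 8.** *Let $N\ge2$, let $T\ge2$ be a power of two, and put $\Lambda=T+\log N$. There is a set $Z(N,T)=\{(p,y_p):p=1,\dots,N\}$ in general position with the following properties.*

*(a) It has $O(N)$ subsets that are open above. All have at most three points, and at most $N/T$ have exactly three.*

*(b) It has $O(N\Lambda^4)$ subsets of size at most five that are open below.*

*(c) It has $O(N^2\Lambda^4)$ 6-holes.*

*Proof.* Put $w(p)=0$ if $T\nmid p$. Otherwise let $w(p)$ be four times the largest power of two dividing $p$. Put $d(p)=p+w(p)$, and order the indices by increasing $d$, breaking ties arbitrarily.

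Place the points in this order, each sufficiently far below the previous ones. Then the following hold whenever $p<s<q$.

- The point $s$ is below $pq$ exactly when it is placed after both $p$ and $q$.
- In that case, $s$ lies inside the triangle $pqz$ for every $z$ placed after $s$.

If $T\nmid s$ and $p<s<q$, then $d(s)<d(q)$, so $s$ is above $pq$. Hence a set that is open above is contained in some $\{s,s+1\}$, or in some $\{s-1,s,s+1\}$ with $T\mid s$. This proves (a).

Put $\omega(q)=\max(w(q),T)$. Suppose that $p$ is placed before $q$ and that $|p-q|>2\omega$, where $\omega=\omega(q)$. Since $p\le d(p)\le d(q)\le q+\omega$, we have $p<q-2\omega$. Let $s$ be the odd multiple of $\omega$ in $[q-2\omega,q)$. Then $w(s)=4\omega$, so
$$d(q)<d(s)<q+4\omega .$$
Thus $s$ is below $pq$, and it is inside $pqz$ whenever $d(z)\ge q+4\omega$.

It follows that if $p$ is the first-placed point of a set that is open below, then every other point $q$ of the set satisfies $|q-p|\le2\omega(q)$. If $p$ and $z$ are the first-placed and last-placed vertices of a hole, then every other vertex $q$ satisfies $|q-p|\le2\omega(q)$ or $|q-d(z)|\le4\omega(q)$.

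For any real $x$, only $O(\Lambda)$ indices $q$ satisfy $|q-x|\le4\omega(q)$. Indeed, at most $8T+1$ of them are not multiples of $T$, and the others include at most 17 of each 2-adic valuation. This proves (b) and (c). ∎

### 4.2. Parameters

Let $r$ be a large integer and set
$$M=2^r,\quad R=10r,\quad k=2^R=M^{10},\quad B=2^{20R},$$
$$\beta=B^{-4R},\quad \eta=B^{-6R-2},\quad \gamma=B^{8R+1}.$$
Let $K$ be any integer with $B^{5R+2}\le K\le B^{6R-2}$. Then $\log K=\Theta(r^2)$. In particular, $\log K=o(M)$, and every fixed power of $M$ is $o(K)$.

Let $x_1>\dots>x_k$ be the numbers $\sum_{m=0}^{R-1}\xi_mB^{-m}$ with $\xi_m\in\{0,1\}$. The *sites of index $i$* are the numbers $x_i+j\beta$ for $1\le j\le M$. Distinct sites are at least $\beta$ apart. Define
$$\sigma_i(t)=\frac{\gamma\beta}{t-x_i}=\frac{B^{4R+1}}{t-x_i}.$$
If $t$ is within $\beta$ of a site of index less than $i$, then $B^{-R}\le t-x_i\le2$. Hence
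$$0<\sigma_i(t)\le\frac KB,\qquad \frac{B}{4\beta}\le|\sigma_i'(t)|\le B^{6R+1}. \tag{5}$$

**Lemma 9.** *If $t$ is within $\eta$ of a site of index less than $i$, then $\sigma_i(t)$ is within $M^{-2}$ of an integer.*

*Proof.* First let $t$ be the site itself. For some $0\le s<R$,
$$t-x_i=B^{-s}\Big(1+\sum_{m\ge1}a_mB^{-m}\Big).$$
Here $a_m\in\{0,\pm1\}$, except that $a_{4R-s}$ is an integer between 1 and $M$. In particular, $|a_m|\le2^m$.

The reciprocal of the bracket is $\sum_{m\ge0}b_mB^{-m}$, where $b_0=1$ and $b_m=-\sum_{l=1}^ma_lb_{m-l}$. By induction, the $b_m$ are integers with $|b_m|\le4^m$. In
$$\sigma_i(t)=\sum_{m\ge0}b_mB^{4R+1+s-m},$$
the terms with $m\le4R+1+s$ are integers. The remaining terms have total absolute value at most $2\cdot4^{5R+1}/B=8\cdot2^{-10R}$.

By (5), moving $t$ by at most $\eta$ changes $\sigma_i(t)$ by at most $1/B$. The two errors sum to less than $M^{-2}$. ∎

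### 4.3. The point set

**Blocks.** For each $i\le k$, define *chart $i$* on the half-plane $y>0$ by
$$X=\frac{x-x_i}{\beta y},\qquad Y=\frac\gamma y-\gamma .$$
This projective map preserves convex hulls in the half-plane.

Put $\phi(j)=(M^2-j^2)/(2M^2)$. In chart $i$, the unperturbed *block* $G_i$ consists of $M$ *layers*. Layer $j$ consists of the points
$$(X,Y)=(j,\ l+\phi(j)),\qquad l\in\mathbb Z,$$
with $|l|\le K$ for $1\le j<M$ and $|l|\le2K$ for $j=M$. We call layer $M$ the *front layer*.

Since $x=x_i+\beta X\gamma/(\gamma+Y)$, every point of layer $j$ satisfies
$$|x-(x_i+j\beta)|\le3\beta MK/\gamma<\eta. \tag{6}$$

Now perturb each layer by moving its $p$-th point, in order of increasing $Y$, to $X=j-\varepsilon y_p$. The numbers $y_p$ come from $Z(2K+1,M)$ if $j<M$, and from $Z(4K+1,2)$ if $j=M$. Each layer becomes an affine copy, in the chart, of a set from Lemma 8. For layers, "above" means towards smaller $X$. For small $\varepsilon>0$, every point stays within $\eta$ of its site in the $x$-coordinate.

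**Stacking and guards.** Multiply the $y$-coordinates of $G_i$ by $\lambda^{2i}$, where $\lambda$ is large. Rescale chart $i$ accordingly, so that the chart coordinates of $G_i$ are unchanged.

For each $2\le i\le k$, add a set $S_i$ of *guards* at height $\lambda^{2i-1}$. For every site $t$ of index less than $i$, it contains two guards, with $x$-coordinates
$$t\pm\frac\beta4\left(1+\frac1i\right).$$
These offsets lie between $\beta/4$ and $\beta/2$ and decrease strictly with $i$. So the only points lower than $S_i$ whose $x$-coordinates lie in the closed interval between these two guards are the points of the layer at $t$. There are at most $2k^2M$ guards in total.

The levels, from lowest to highest, are $G_1,S_2,G_2,\dots,S_k,G_k$. As $\lambda\to\infty$, the following happens in chart $i$:

- Every point on a level higher than $G_i$ tends to $(0,-\gamma)$, which is to the left of all layers.
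- A point $c$ on a lower level tends to infinity in direction $(1,\sigma_i(x(c)))$, which is to the right of all layers.

Choose $\varepsilon$ sufficiently small, then $\lambda$ sufficiently large, and finally make a sufficiently small perturbation into general position. Call the resulting set $P$.

Below, we exclude a candidate hole only by exhibiting a point in the interior of a triangle spanned by three of its vertices. There are finitely many such conditions, and each is stable under small perturbations. We may therefore verify them in the limiting configurations.

### 4.4. Restrictions on holes

Let $F$ be the vertex set of a hole of $P$. In the first two observations, left and right refer to chart $i$.

**(O1)** *If $F$ has a point to the left of layer $j$ of $G_i$, its part in that layer is empty or open above. If $F$ has a point to the right, that part is empty or open below.*

Indeed, use coordinates $(Y,(j-X)/\varepsilon)$. The layer is then a translate of the set from Lemma 8, and the other point tends to vertical infinity.

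**(O2)** *Given two points $p,q\in F$ on opposite sides of a layer, there are at most three candidates for points of $F$ in that layer.*

In the limit, $pq$ crosses the line of the layer at some point $z$. Suppose $b\in F$ is in the layer. Any layer point strictly between $b$ and $z$ would lie inside $pqb$. So $b$ is $z$ or the nearest layer point on one side of $z$.

**(O3)** *Suppose that $F$ contains $a\in G_i$ and a point $c$ of a layer $C$ in a lower block. Then every point of $F$ on a level lower than $G_i$ belongs to $C$ or is one of the two guards of $C$ in $S_i$.*

For any other lower point $q$, one of these two guards has its $x$-coordinate strictly between those of $c$ and $q$. It lies above the segment $cq$. At the scale of $S_i$, the point $a$ is at vertical infinity, so the guard lies inside $acq$.

The next lemma is the main restriction.

**Lemma 10.** *In the situation of (O3), suppose that $a$ is not in the front layer. Then $F\cap S_i=\emptyset$ and $|F\cap G_i|\le3$. For a given $c$, at most $|G_i|$ triples can occur as $F\cap G_i$ in this way.*

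*Proof.* Work in chart $i$, in the limit. By (5), the ray from $a$ towards any lower point meets the line $X=M$ at a point with
$$|Y|\le K+1+MK/B<2K-1.$$
The front layer contains every integer point of this line with $|Y|\le2K$.

Let $g\in S_i$ be a guard of $C$. Then $|x(g)-x(c)|\ge\beta/5$. By (5), the slopes of the rays from $a$ towards $g$ and $c$ differ by at least $B/20>1$. The wedge between these rays therefore has a front point in its interior. Hence $g\notin F$, and $F\cap S_i=\emptyset$ by (O3).

By Lemma 9, $\sigma=\sigma_i(x(c))$ is an integer plus some $\theta$ with $|\theta|\le M^{-2}$. Project $G_i$ towards $c$ onto the line $X=M$ by
$$\pi(X,Y)=Y+\sigma(M-X).$$
A point lies inside the limiting triangle $pqc$ if its $\pi$-value is strictly between those of $p$ and $q$, and it has larger $X$ than the point of the segment $pq$ with the same $\pi$-value.

On layer $j$ we have $\pi\in\mathbb Z+\psi(j)$, where
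$$\psi(j)=\phi(j)+\theta(M-j).$$
The function $\psi$ is strictly concave. On $\{1,\dots,M\}$ it is strictly decreasing, because
$$\psi(j)-\psi(j+1)=\frac{2j+1}{2M^2}+\theta>0 .$$
Also $\psi(M)=0$ and $\psi(1)<1$.

Call the points of $G_i$ with $\lfloor\pi\rfloor=m$ *row $m$*. A row has at most one point in each layer. Take three points of a row, in layers $j_1<j_2<j_3$. As $\psi$ is strictly concave and decreasing, the segment joining the outer two attains the $\pi$-value of the middle one at some $X<j_2$. So the middle point lies inside the triangle spanned by the outer two and $c$. Hence $F$ contains at most two points of a row, and two such points are consecutive in the row.

Let $a$ be in row $m$, so that $m<\pi(a)<m+1$. If $q\in G_i$ has $\pi(q)\notin[m,m+1]$, then one of the front points $(M,m)$ and $(M,m+1)$ lies inside $aqc$. So $F\cap G_i$ is contained in row $m$ together with $(M,m+1)$.

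Thus $|F\cap G_i|\le3$. In the case of equality, $F\cap G_i$ is determined by two consecutive points of a row, and there are at most $|G_i|$ such pairs. ∎

### 4.5. Counting the 6-holes

Let $F$ be a 6-hole. In every application of Lemma 8 we have $\Lambda=O(M)$. For front layers we have $\Lambda=O(\log K)$.

**Case 1: $F$ lies in one block.** By Lemma 8(c), the individual layers of a block contain $O(M^5K^2)$ 6-holes in total.

If $F$ meets several layers, choose the two extreme ones in at most $M^2$ ways. By (O1) and Lemma 8, there are $O(K\cdot KM^4)$ choices for the parts of $F$ in those layers. By (O2), there are $O(M^4)$ choices for the remaining points. Over all blocks, this case contributes $O(kM^{10}K^2)=O(k^2K^2)$ holes.

**Case 2: $F$ contains a guard $g$ and meets at most one block.** There are $M^{O(1)}$ choices for the guards in $F$. If $F$ meets a block, choose the block and the occupied layer farthest from $g$ in its chart. By (O1), the part of $F$ in that layer has $M^{O(1)}K$ choices. By (O2), the rest has $M^{O(1)}$ choices. This case contributes $M^{O(1)}K=O(K^2)$ holes.

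**Case 3: $F$ meets at least two blocks.** Let $G_i$ be the highest of them, and put $A=F\cap G_i$. By (O3), the points of $F$ on lower levels lie in one layer $C$ or are among its two guards in $S_i$. There are at most $k^2M$ choices of $(i,C)$. By (O1), $F\cap C$ is open above, so it has $O(K)$ choices. We distinguish three subcases.

*(3a) $F$ contains a guard higher than $G_i$.* Given the guards and $F\cap C$, observation (O2) leaves $M^{O(1)}$ choices for $A$. This subcase contributes $M^{O(1)}K=O(K^2)$ holes.

*(3b) There is no such guard, and $A$ lies in the front layer.* By (O1), $A$ is open below, so it has $O(K\log^4K)$ choices. There are at most four choices for the set of guards. This subcase contributes $O(k^2MK^2\log^4K)$ holes.

*(3c) There is no such guard, and $A$ has a point outside the front layer.* By Lemma 10, $F=A\cup(F\cap C)$ and $|A|\le3$. By Lemma 8(a), $|F\cap C|\le3$. So both parts are triples.

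In any one block, the number of triples that are open above in a layer is at most
$$(M-1)\frac{2K+1}{M}+\frac{4K+1}{2}=O(K).$$
For each such triple and each $i$, Lemma 10 leaves $O(MK)$ choices for $A$. This subcase contributes $O(k^2MK^2)$ holes.

Altogether,
$$|P|\ge kMK,\qquad h_6(P)=O(k^2MK^2\log^4K). \tag{7}$$

Finally, let $n$ be large. Choose the largest $r$ with $kMB^{5R+2}\le n$, and put $K=\lceil n/(kM)\rceil$. Then $\log_2n=100R^2+O(R)$, while $\log_2B^{6R-2}=120R^2-40R$. So $K$ lies in the permitted range.

Deleting a vertex of the convex hull creates no new hole. We may therefore reduce $P$ to exactly $n$ points, and (7) gives
$$h_6(n)=O\left(n^2r^8\,2^{-r}\right).$$
Since $r=\Theta(\sqrt{\log n})$, Theorem 2 follows. ∎

## 5. Remaining questions

The constant obtained in Theorem 1 is extremely small, and we have not tried to optimize it. The order of $h_6(n)$ remains open: it lies between $\Omega(n)$ and $n^2e^{-c\sqrt{\log n}}$. We do not know whether $h_6(n)=n^{2-o(1)}$.

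## References

1. O. Aichholzer, M. Balko, T. Hackl, J. Kynčl, I. Parada, M. Scheucher, P. Valtr, B. Vogtenhuber. A superlinear lower bound on the number of 5-holes. *J. Combin. Theory Ser. A* 173 (2020). arXiv:1703.05253.
2. O. Aichholzer, R. Fabila-Monroy, H. González-Aguilar, T. Hackl, M. A. Heredia, C. Huemer, J. Urrutia, P. Valtr, B. Vogtenhuber. On $k$-gons and $k$-holes in point sets. arXiv:1409.0081 (2014).
3. O. Astudillo-Marbán, O. Solé-Pi. There are many 5-holes. arXiv:2603.18484 (2026).
4. I. Bárány, Z. Füredi. Empty simplices in Euclidean space. *Canad. Math. Bull.* 30 (1987).
5. I. Bárány, Gy. Károlyi. Problems and results around the Erdős–Szekeres convex polygon theorem. *Japanese Conference on Discrete and Computational Geometry* (2001), 91–105.
6. I. Bárány, P. Valtr. Planar point sets with a small number of empty convex polygons. *Studia Sci. Math. Hungar.* 41 (2004), 243–266.
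7. B. Bukh, J. Matoušek, G. Nivasch. Lower bounds for weak epsilon-nets and stair-convexity. *Israel J. Math.* 182 (2011).
8. A. García. A note on the number of empty triangles. *Computational Geometry (EGC 2011)*, LNCS 7579 (2012). Identity (1) is also restated in [1, Section 3].
9. T. Gerken. Empty convex hexagons in planar point sets. *Discrete Comput. Geom.* 39 (2008).
10. J. D. Horton. Sets with no empty convex 7-gons. *Canad. Math. Bull.* 26 (1983).
11. C. M. Nicolás. The empty hexagon theorem. *Discrete Comput. Geom.* 38 (2007).
12. C. M. Nicolás. Visibility sets, empty pentagons, and sufficient conditions for hexagons. arXiv:2610.23553 (2026).
13. R. Pinchasi, R. Radoičić, M. Sharir. On empty convex polygons in a planar point set. *J. Combin. Theory Ser. A* 113 (2006).
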